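\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\N}{{\mathbb{N}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\A}{{\mathcal{A}}}
\newcommand{\Tot}{{\mathrm{Tot}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\Sym}{{\mathrm{Sym}}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{noname}[lemma]{}

\begin{document}

\title[Collatz problems and simplicity]{Representing Collatz problems as simplicity of finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to every map of Collatz type a finitely presented group and a finitely presented algebra, each of which is simple exactly when all orbits of the map terminate. It follows that simplicity is a $\Pi^0_2$-complete property of finite presentations, both of groups and of algebras, and that it remains so when a solution of the word problem is supplied with the presentation.
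\end{abstract}
\maketitle

\section{Introduction}

Since the work of Adian and Rabin \cite{Rabin} in the 1950s, it has been known that almost no interesting property of a group can be decided from a finite presentation. The finer problem is to locate each property in the arithmetical hierarchy (see \cite{Miller} for a survey). Being trivial, finite or abelian is $\Sigma^0_1$-complete. Boone and Rogers \cite{BR} proved that having solvable word problem is $\Sigma^0_3$-complete, and Lempp \cite{Lempp} proved that being torsion-free is $\Pi^0_2$-complete.

Simplicity is a $\Pi^0_2$ property: a nontrivial group is simple when every word either is trivial or normally generates the group. The Adian--Rabin construction shows that it is $\Sigma^0_1$-hard. Stronger lower bounds are easy to obtain if infinitely many relations are allowed \cite{BCR}, but the embedding theorems that restore finite presentability destroy simplicity. This difficulty is close to the Boone--Higman conjecture \cite{BH,BBMZ}, a proof of which has recently been announced \cite{OpenAI}. By a well-known argument, that conjecture implies that the finite presentations of simple groups cannot be computably enumerated. This still leaves room for simplicity to be $\Sigma^0_2$, and as far as we know its exact position has not been determined.\vspace{.2truecm}

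In operator algebras, on the other hand, simplicity can often be read off from generators and relations. The algebras $\mathcal{O}_{A,B}$ of Katsura \cite{Katsura} are generated by partial unitaries and partial isometries obeying carry relations of the form $u^As=su^B$. Exel and Pardo \cite{EP1} organized these relations into a semigroupoid and let the associated inverse semigroup act on a space of infinite paths. Under mild hypotheses, they showed that $\mathcal{O}_{A,B}$ is simple exactly when this action is minimal and topologically free. They also turned freeness into arithmetic: $u^l$ fixes a path when all the numbers $l\prod B/A$ computed along it are integers \cite[Section 7]{EP1}. Their later work \cite{EP2} joined this picture to that of self-similar groups, where the corresponding Thompson-like groups had been studied by Scott \cite{Scott} and Nekrashevych \cite{Nek1,Nek2}.

Iterated multiplication by fractions is also a model of computation. Conway \cite{Conway} simulated counter machines by maps of Collatz type, and Kurtz and Simon \cite{KS} showed that deciding whether all orbits of such a map terminate is $\Pi^0_2$-complete. Computation was encoded in Thompson-like groups by McKenzie and Thompson \cite{MT}. Bartholdi and Mitrofanov \cite{BM} ran counter machines on the sections of commutators in self-similar groups, and theirs is the closest precedent for our encoding.\vspace{.2truecm}

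In this paper we use the method of Exel and Pardo to prove that \emph{simplicity of finitely presented groups is $\Pi^0_2$-complete}, and that the same holds for algebras over any computable field. Hardness persists in a family with uniformly solvable word problem, so it does not come from the difficulty of recognizing trivial words. The plan is to build an inverse semigroup action whose topological freeness says that a given Collatz map always terminates. The obvious attempt, storing the current integer $n$ as a power $t^n$ of a generator subject to carry relations, cannot succeed: the exponents that survive a carry form a subgroup of $\Z$, so one can test divisibility but never its failure. We therefore store $n$ as the distance between two further generators, that is, in the commutator $[b,t^nct^{-n}]$. The carries act on this distance by affine maps which may depend on its residue class. The commutator acts trivially on the path space as long as the orbit of $n$ continues, and a nonterminating orbit produces a proper normal subgroup. The main point is to arrange that nothing else does.\vspace{.2truecm}

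The paper is arranged in the following way. Section 2 collects what we need about self-similar actions and their groups $V(G)$ and algebras $\A(G)$. In Section 3 we give a finite presentation of $V(G)$, and in Section 4 a criterion for simplicity. Section 5 constructs the action attached to a Collatz system, and Section 6 characterizes when its group and its algebra are simple. In Section 7 we choose the counter machines to be simulated, and in Section 8 we solve the resulting word problems. Section 9 contains the main theorem and its consequences.

\section{Summary on self-similar actions}

We begin by fixing terminology; the constructions recalled here come from \cite{Nek1,EP2,MS}. Throughout, $X$ is an alphabet of $d\geq 3$ letters, $X^*$ and $X^\omega$ are the sets of finite and infinite words, and $\F$ is a field. Algebras are associative and unital. A \emph{complete prefix code} is a finite set of words $w$ whose cylinders $wX^\omega$ partition $X^\omega$.

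\begin{definition}
A \emph{self-similar action} of a group $G$ is an action of $G$ on $X$, together with \emph{sections} $g|_x\in G$ satisfying $(gh)|_x=g|_{h(x)}\,h|_x$. It extends to words by
$$g(xw)=g(x)\,g|_x(w),\qquad g|_{xw}=(g|_x)|_w .$$
The resulting action on $X^\omega$ is \emph{not} assumed to be faithful.
\end{definition}

\begin{noname}\label{Blocks}
Let $G_0\leq G$ have a finite left transversal $(t_j)$, and let $\varphi\colon G_0\to G$ be a homomorphism. Take one letter $x_j$ for each $t_j$. If $gt_j=t_{j'}g_0$ with $g_0\in G_0$, set $g(x_j)=x_{j'}$ and $g|_{x_j}=\varphi(g_0)$. This is a self-similar action, and so is any finite disjoint union of such blocks of letters.
\end{noname}

\begin{noname}\label{Germs}
The rule $g\cdot x=g(x)\cdot g|_x$ makes $X^*\times G$ a left cancellative monoid, which takes the place of the semigroupoid of \cite{EP1}. Its inverse semigroup $\mathcal S(G)$ consists of $0$ and the triples $(u,g,v)\in X^*\times G\times X^*$. The triple $(u,g,v)$ acts on $X^\omega$ by the partial map $v\eta\mapsto u\,g(\eta)$, and its \emph{restrictions} are the triples $(u\,g(w),g|_w,vw)$. Two triples have the same \emph{germ} at $\xi$ if they have a common restriction whose last coordinate is a prefix of $\xi$. Germs form a groupoid $\mathcal G$, with product induced by $(u,g,v)(v,h,w)=(u,gh,w)$.

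As in \cite[Section 7]{EP1}, the action of $\mathcal S(G)$ is \emph{topologically free} if, whenever a triple fixes a neighbourhood of $\xi$ pointwise, its germ at $\xi$ is a unit.
\end{noname}

\begin{definition}\label{Def:V}
A \emph{table} is a finite set of triples whose first coordinates list a complete prefix code without repetition, and whose last coordinates do the same. The germs of a table form a bisection of $\mathcal G$ with source and range $X^\omega$. These bisections form a group $V(G)$, which acts on $X^\omega$.

For $l$ large, the \emph{expansion} of a table to level $l$ consists of all restrictions of its triples whose last coordinate has length $l$. By compactness, two tables define the same element exactly when their expansions agree at some level. We write $T$ for the subgroup given by tables whose middle coordinates are all $1$.
\end{definition}

\begin{definition}\label{Def:A}
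The algebra $\A(G)$ is generated by the group algebra $\F G$ and elements $s_x,s_x^*$ $(x\in X)$, subject to
$$s_x^*s_y=\delta_{x,y},\qquad \sum_{x\in X}s_xs_x^*=1,\qquad gs_x=s_{g(x)}\,g|_x .$$
\end{definition}

It suffices to impose the last relation for generators $g$ of $G$, so $\A(G)$ is finitely presented when $G$ is. Write $s_u=s_{x_1}\cdots s_{x_l}$ and $s_u^*=s_{x_l}^*\cdots s_{x_1}^*$ for $u=x_1\cdots x_l$. Then $\A(G)$ is spanned by the monomials $s_ugs_v^*$, and it is graded by $|u|-|v|$. Letting $s_ugs_v^*$ act as $(u,g,v)$, and as zero where the latter is undefined, we obtain a module with basis $X^\omega$. In the same way, for each $\xi$ we obtain a module whose basis is the set of germs with source $\xi$.

\begin{noname}\label{Facts}
We will use two known results.
\begin{enumerate}
\item The Higman--Thompson groups $V_{d,r}$ are finitely presented, and they are simple for $d$ even \cite{Higman}. Here $T=V_{d,1}$, and the pointwise stabilizer in $T$ of a cylinder $xX^\omega$, $x\in X$, is a copy of $V_{d,d-1}$.
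\item The image of $V(G)$ in $\mathrm{Homeo}(X^\omega)$, which is the R\"over--Nekrashevych group of the faithful quotient of $G$, has simple commutator subgroup \cite[Theorem 4.7]{Nek2}.
\end{enumerate}
\end{noname}

\section{A finite presentation of $V(G)$}

The presentation below goes back to Scott \cite{Scott} and Nekrashevych \cite{Nek2} for faithful actions. We include a proof, because our actions are not faithful and we need the presentation to be computable.

For $\sigma\in T$ and nonempty words $u,v$, write $\sigma\colon u\to v$ if $\sigma(u\eta)=v\eta$ for all $\eta$. Fix distinct letters $o,o'$, and let $T_o=\{\sigma\in T\mid \sigma\colon o\to o\}$. For $\pi\in\Sym(X)$, let $\pi^{[v]}\in T$ send $vx\eta$ to $v\pi(x)\eta$ and fix all other points. Let $\pi_g$ be the permutation of $X$ given by $g\in G$.

\begin{lemma}\label{Lem:Trans}
For any nonempty words $u,v$ there is $\sigma\colon u\to v$. If $(u,u')$ and $(v,v')$ are pairs of incomparable words, we can also require $\sigma\colon u'\to v'$.
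\end{lemma}
\begin{proof}
Extend both sides to complete prefix codes. Their sizes are at least $d\geq3$ and congruent to $1$ modulo $d-1$. Subdividing other words makes the sizes equal.
\end{proof}

\begin{definition}\label{Def:Pres}
Let $\widetilde V$ be the quotient of the free product $T*G$ by the following relations. First,
\begin{enumerate}
\item[(R1)] $[\sigma,g]=1$ for $\sigma\in T_o$ and $g\in G$.
\end{enumerate}
By (R1), the element $g^{[v]}:=\sigma g\sigma^{-1}$, where $\sigma\colon o\to v$, does not depend on $\sigma$. The remaining relations are, for $g,h\in G$,
\begin{enumerate}
\item[(R2)] $[g^{[o]},h^{[o']}]=1$;
\item[(R3)] $g^{[o]}=\pi_g^{[o]}\prod_{x\in X}(g|_x)^{[ox]}$.
\end{enumerate}
\end{definition}

\begin{noname}\label{Conseq}
Clearly $\sigma g^{[u]}\sigma^{-1}=g^{[v]}$ whenever $\sigma\colon u\to v$. Hence, by Lemma \ref{Lem:Trans}, $g^{[u]}$ and $h^{[v]}$ commute for all incomparable $u,v$, and (R3) holds with $o$ replaced by any nonempty word.

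It is enough to impose (R1) and (R2) on generators of $T_o$ and $G$. In their presence, the identity $(gh)|_x=g|_{h(x)}h|_x$ shows that the right side of (R3) is a homomorphic function of $g$. So it is also enough to impose (R3) on generators.
\end{noname}

\begin{proposition}\label{Prop:Pres}
The groups $\widetilde V$ and $V(G)$ are isomorphic.
\end{proposition}
\begin{proof}
Map $T$ identically, and send $g$ to the table formed by $(o,g,o)$ and the triples $(x,1,x)$, $x\neq o$. The relations hold in $V(G)$. If $\sigma\colon v\to\sigma(v)$ for all $v\in X^l$, then
\begin{equation}\label{eq:NF}
\sigma\prod_{v\in X^l}g_v^{[v]}\quad\text{is sent to the table}\quad\{(\sigma(v),g_v,v)\mid v\in X^l\}.
\end{equation}
Thus the map is onto.

For $l\geq1$, the products $\prod_{v\in X^l}g_v^{[v]}$ form a subgroup $N_l$ of $\widetilde V$, normalized by $\Sym(X^l)\leq T$. Put $M_l=\Sym(X^l)N_l$. By (R3) we have $M_l\subseteq M_{l+1}$, so $M=\bigcup_lM_l$ is a subgroup containing every $g^{[v]}$. Given $\sigma\in T$, for large $l$ the element $\sigma^{-1}$ maps each $v\in X^l$ to a nonempty word, and then $\sigma^{-1}N_l\sigma\subseteq M$. Hence $MT\subseteq TM$, and so $\widetilde V=TM$. Consequently every element of $\widetilde V$ has the form \eqref{eq:NF} for some $l$.

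Applying (R3) to each factor rewrites such an element in the same form at level $l+1$, and replaces its table by the expansion to that level. If the element maps to $1$, some expansion is $\{(v,1,v)\}$. At that level $\sigma=1$ and every $g_v=1$, so the element is trivial.
\end{proof}

\begin{corollary}\label{Cor:FP}
Fix $X$. From a finite presentation of $G$, together with the permutations and sections of its generators, one can compute a finite presentation of $V(G)$. Its numbers of generators and relators depend only on $d$ and on the corresponding numbers for $G$.
\end{corollary}
\begin{proof}
By (\ref{Facts}), we may fix once and for all a finite presentation of $T$ and a finite generating set of $T_o$. Fix also words representing the elements $\pi^{[o]}$, an element $o\to o'$, and elements $o\to ox$ for $x\in X$. Now apply (\ref{Conseq}) and Proposition \ref{Prop:Pres}.
\end{proof}

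\begin{corollary}\label{Cor:Perfect}
Suppose that $d$ is even and that $\prod_{x}g|_x\in[G,G]$ for all $g$ in a generating set of $G$. Then $V(G)$ is perfect.
\end{corollary}
\begin{proof}
In the abelianization $T$ vanishes, by (\ref{Facts}), and the class of $g^{[v]}$ does not depend on $v$. So (R3) kills the generators of $G$.
\end{proof}

\section{Null elements and topological freeness}

Here we compare the germs of elements of $G$ with their action on $X^\omega$, and deduce a criterion for simplicity that applies to $V(G)$ and $\A(G)$ at once.

\begin{definition}
Let $u,w\in X^l$. For $\alpha=\sum\lambda_gg\in\F G$ and $Y\subseteq G$, put
$$\alpha_{u,w}=\sum_{g(w)=u}\lambda_g\,g|_w\in\F G,\qquad Y_{u,w}=\{g|_w\mid g\in Y,\ g(w)=u\}.$$
We call the $\alpha_{u,w}$ the \emph{entries} of $\alpha$ at level $l$. We say that $\alpha$ is \emph{null} if all its entries at some level are zero in $\F G$. An element $g\in G$ is \emph{null} if $g-1$ is, that is, if for some $l$ we have $g(w)=w$ and $g|_w=1$ for all $w\in X^l$.
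\end{definition}

Entries of entries are entries at a deeper level. In $\A(G)$ we have $s_u^*\alpha s_w=\alpha_{u,w}$ and $\alpha=\sum_{u,w}s_u\alpha_{u,w}s_w^*$.

\begin{lemma}\label{Lem:Null}
\begin{enumerate}
\item An element $\alpha\in\F G$ vanishes in $\A(G)$ if and only if it is null.
\item A table is trivial in $V(G)$ if and only if each of its triples has the form $(v,g,v)$ with $g$ null.
\item Let $a\in\A(G)$ be homogeneous of degree $n$. For large $l$, one can compute elements of $\F G$ representing the products $s_u^*as_w$ with $|w|=l$ and $|u|=l+n$. All these products vanish if and only if $a=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Null elements clearly vanish. If $\alpha$ vanishes, apply it to the unit germ at $\xi$. For a long prefix $w$ of $\xi$, two elements of the support of $\alpha$ have the same germ at $\xi$ exactly when they give the same pair $(g(w),g|_w)$. So $\alpha_{u,w}=0$ for all $u$, and the same holds for every extension of $w$. Compactness provides a common level.

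(2) A trivial table acts trivially on $X^\omega$. A triple $(u,g,v)$ that fixes its domain has $uX^\omega=vX^\omega$, so $u=v$. The rest follows from Definition \ref{Def:V}.

(3) Take $l\geq|v|$ for every monomial $s_{v'}gs_v^*$ occurring in $a$, and use the defining relations.
\end{proof}

\begin{lemma}\label{Lem:TopFree}
The following are equivalent:
\begin{enumerate}
\item Every $g\in G$ acting trivially on $X^\omega$ is null.
\item The action of $\mathcal S(G)$ is topologically free.
\item The action of $V(G)$ on $X^\omega$ is faithful.
\end{enumerate}
If they fail, then $V(G)$ has an infinite proper quotient and $\A(G)$ is not simple.
\end{lemma}
\begin{proof}
Assume (1). A triple fixing a neighbourhood of $\xi$ has a restriction $(w,h,w)$ around $\xi$ with $h$ acting trivially. As $h$ is null, the germ is a unit, which gives (2). Under (2), a table acting trivially has only unit germs, which gives (3). For $(3)\Rightarrow(1)$, consider the table $\{(\emptyset,g,\emptyset)\}$.

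If the conditions fail, the image of $V(G)$ in $\mathrm{Homeo}(X^\omega)$ is a proper quotient containing $T$. Moreover, if $g$ violates (1), then $g-1$ is nonzero in $\A(G)$ and annihilates the module with basis $X^\omega$.
\end{proof}

Conditions of type (1) appear as loose faithfulness in \cite{MS}. Since $\mathcal G$ need not be Hausdorff, they do not by themselves make $\A(G)$ simple (see \cite{SS}). So we will verify a stronger one.

\begin{definition}
A finite set $Y\subseteq G$ is \emph{separated} if its elements take pairwise distinct values on some word. The action is \emph{eventually separated} if for each finite $Y\subseteq G$ there is $l$ such that $Y_{u,w}$ is separated for all $u,w\in X^l$.
\end{definition}

\begin{remark}\label{Rem:Sep}
If $\alpha\neq0$ in $\F G$ has separated support, then some entry of $\alpha$ is a nonzero multiple of a single element of $G$. In particular $\alpha$ is not null.
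\end{remark}

\begin{proposition}\label{Prop:Criterion}
If the action is eventually separated, then the conditions of Lemma \ref{Lem:TopFree} hold and $\A(G)$ is simple. If in addition $V(G)$ is perfect, then $V(G)$ is simple.
\end{proposition}
\begin{proof}
Let $g$ act trivially, and take $Y=\{1,g\}$. At a suitable level each set $Y_{w,w}=\{1,g|_w\}$ is separated. Since $g|_w$ acts trivially, $g|_w=1$. So the conditions hold, and the claim on $V(G)$ follows from (\ref{Facts})(2).

Let $0\neq a\in\A(G)$, and let $a_n$ be a nonzero homogeneous component of $a$. By Lemma \ref{Lem:Null}(3), some $s_u^*a_ns_w$ is nonzero and is represented by an element $\alpha\in\F G$. By hypothesis, $\alpha$ has a nonzero entry with separated support. By Remark \ref{Rem:Sep}, after lengthening $u$ and $w$ we have $s_u^*a_ns_w=\lambda h$ with $\lambda\in\F^\times$ and $h\in G$. Thus the ideal generated by $a$ contains
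$$a'=\lambda^{-1}h^{-1}s_u^*as_w=1+(\text{a combination of monomials of nonzero degree}).$$

The partial map of a monomial of nonzero degree changes the length of the longest common prefix of any two distinct points of its domain. So it has at most one fixed point. Choose $\xi$ fixed by none of the finitely many monomials above, and let $v$ be a long prefix of $\xi$. For each such monomial $\mu$, either $\mu s_v=0$, or $\mu s_v=s_{v'}g'$ with $v'$ and $v$ incomparable. Hence $s_v^*a's_v=1$.
\end{proof}

\section{The self-similar action of a Collatz system}

We now construct the action. It consists of carry relations that iterate the Collatz map, and of auxiliary letters that detect all group elements except the ones used to store an integer.

\begin{definition}\label{Def:Collatz}
A \emph{Collatz system} consists of an even integer $p\geq2$, a set $D\subseteq\{0,\dots,p-1\}$, a map $f\colon D+p\Z\to\Z$ of the form
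$$f(pk+i)=a_ik+f(i)\qquad(i\in D,\ k\in\Z)$$
with $a_i\in\Z\setminus\{0\}$, and a finite set $E\subseteq D+p\Z$ with $f(E)\subseteq E$. An integer \emph{terminates} if its orbit under $f$ either meets $E$ or leaves the domain of $f$. We denote the whole system by $f$.
\end{definition}

\begin{noname}\label{GroupH}
Write $b_k=t^kbt^{-k}$ and $c_k=t^kct^{-k}$, and let
$$H=\langle\, t,b,c\mid [b_0,c_n]=1\ \ (n\in E)\,\rangle .$$
Then $H=L\rtimes\langle t\rangle$, where $L$ is the right-angled Artin group on the $b_k$ and $c_m$ $(k,m\in\Z)$ in which $b_k$ and $c_m$ commute when $m-k\in E$. We call these generators \emph{lamps}. Any set of lamps generates a retract of $L$, presented by the commutation relations among them. In particular, $[b_k,c_m]\neq1$ if $m-k\notin E$, and $H$ has solvable word problem.

Let $K=\Z^4\rtimes\SL_4(\Z)$, acting on $\Z^4$ by affine maps. This group is finitely presented and perfect. Fix a basis $\tau,\beta,\gamma$ of a free subgroup $F\leq\SL_2(\Z)$. We regard $F\times F$ as a group of block diagonal matrices in $K$, and identify $F$ with $F\times1$. Our group is
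$$G=H\times K .$$
\end{noname}

\begin{noname}\label{Phi}
For $0\leq i<p$ we define a homomorphism $\varphi_i\colon L\rtimes\langle t^p\rangle\to G$. It sends to $1$ every lamp other than the $b_{pk}$ and the $c_{pk+i}$, and it is given by
$$\begin{array}{llll}
t^p\mapsto t^{a_i},& b_{pk}\mapsto b_{a_ik},& c_{pk+i}\mapsto c_{a_ik+f(i)}&\text{if } i\in D,\\[2pt]
t^p\mapsto \tau,& b_{pk}\mapsto \tau^k\beta\tau^{-k},& c_{pk+i}\mapsto \tau^k\gamma\tau^{-k}&\text{if } i\notin D.
\end{array}$$
These formulas respect conjugation by $t^p$. Consider a relator $[b_k,c_{k+n}]$ with $n\in E$. One of its lamps is sent to $1$ unless $k\equiv0$ and $n\equiv i\pmod p$. In that case $i\in D$, and the image has the form $[b_{k'},c_{k'+f(n)}]$, which is trivial because $f(n)\in E$. So $\varphi_i$ is well defined.

We also define homomorphisms $\rho_0,\dots,\rho_3\colon H\to G$ by
$$\begin{array}{c|ccc}
 & t & b & c\\ \hline
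\rho_0 & (\tau,\tau) & (\beta,1) & (1,\gamma)\\
\rho_1 & t^{-\sum_{i\in D}a_i} & 1 & 1\\
\rho_2 & 1 & b^{-|D|} & 1\\
\rho_3 & 1 & 1 & c^{-|D|}
\end{array}$$
Each of them sends every commutator $[b_k,c_m]$ to $1$.
\end{noname}

\begin{definition}\label{Def:Action}
The alphabet $X$ has $d=p^2+20$ letters, of three kinds.
\begin{enumerate}
\item Letters $x_{i,j}$, for $0\leq i,j<p$. For each $i$ they form the block (\ref{Blocks}) given by $\varphi_i$ and the transversal $(t^j)$. Explicitly, if $h=\ell t^\theta$ with $\ell\in L$, and $j'\equiv j+\theta\pmod p$, then
\begin{equation}\label{eq:Section}
h(x_{i,j})=x_{i,j'},\qquad h|_{x_{i,j}}=\varphi_i(t^{-j'}\ell t^{j'})\,\varphi_i(t^{j+\theta-j'}).
\end{equation}
We call $x_{i,j}$ a \emph{working letter} if $i\in D$.
\item Letters $y_0,\dots,y_3$, fixed by $H$, with $h|_{y_j}=\rho_j(h)$.
\item Letters $z_\varepsilon$, for $\varepsilon\in\{0,1\}^4$. For $\kappa\in K$, the letter $\kappa(z_\varepsilon)=z_{\varepsilon'}$ and the section $\kappa'=\kappa|_{z_\varepsilon}\in K$ are determined by $\kappa(\varepsilon+2v)=\varepsilon'+2\kappa'(v)$ for $v\in\Z^4$.
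\end{enumerate}
The factor $K$ fixes the letters of the first two kinds, with trivial sections, and $H$ does the same on those of the third kind. We put $V_f=V(G)$ and $\A_f=\A(G)$.
\end{definition}

\begin{remark}
For a working letter $x=x_{i,j}$ we have $t^ps_x=s_xt^{a_i}$ in $\A_f$. This is Katsura's carry relation with $(A,B)=(p,a_i)$. The letters $z_\varepsilon$ carry the standard affine action \cite{BS}: words of length $l$ in them correspond to $\Z^4/2^l\Z^4$, on which $K$ acts by reduction.
\end{remark}

\begin{lemma}\label{Lem:Perfect}
The group $V_f$ is perfect.
\end{lemma}
\begin{proof}
The number $d$ is even. The abelianization of $G$ is free abelian on $t,b,c$, since $K$ is perfect. Elements of $K$ have all their sections in $K$. For $i\in D$, the block $x_{i,0},\dots,x_{i,p-1}$ contains exactly one nontrivial section of each of $t$, $b$ and $c$. These are $t^{a_i}$, $b$ and a conjugate of $c$, respectively. The sections at $y_1,y_2,y_3$ cancel their total contribution, and all remaining sections lie in $K$. So Corollary \ref{Cor:Perfect} applies.
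\end{proof}

\section{Simplicity of $V_f$ and $\A_f$}

In this section we follow the lamps of a finite set of group elements along a path. Their distances evolve under $f$, and this will decide topological freeness.

\begin{definition}
For finite sets $I,J\subseteq\Z$, let
$$H(I,J)=\{\ell t^\theta\mid \theta\in\Z,\ \ell\in\langle b_k,c_m\mid k\in I,\ m\in J\rangle\}.$$
A \emph{carrier} is either $K$ or one of the sets $H(I,J)$, considered together with the pair $(I,J)$. The carrier $K$ is \emph{tame}, and $H(I,J)$ is \emph{tame} if the difference set $J-I$ is contained in $E$. This includes the case where $I$ or $J$ is empty.
\end{definition}

\begin{lemma}\label{Lem:Step}
Let $Y\subseteq G$ have its projection to $H$ contained in $H(I,J)$, and let $x,x'\in X$.
\begin{enumerate}
\item If $x$ is not a working letter, then $Y_{x',x}$ lies in a tame carrier.
\item If $x=x_{i,j}$ is a working letter, then $Y_{x',x}$ is empty unless $x'=x_{i,j'}$ for some $j'$. In that case $Y_{x',x}\subseteq H(I',J')$, where
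$$I'=\{a_ik\mid j'+pk\in I\},\qquad J'=\{a_ik+f(i)\mid j'+pk+i\in J\}.$$
Moreover, $J'-I'\subseteq f\big((J-I)\cap(i+p\Z)\big)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (1), all sections at $x$ lie in one of the groups $K$, $\langle t\rangle$, $\langle b\rangle$, $\langle c\rangle$, depending only on $x$. Part (2) follows from \eqref{eq:Section}, since conjugation by $t^{-j'}$ lowers the index of each lamp by $j'$. For the last assertion, note that $a_i(k'-k)+f(i)=f(p(k'-k)+i)$.
\end{proof}

\begin{lemma}\label{Lem:Tame}
Let $Y$ be a finite subset of a tame carrier. Then $Y$ is separated, and each $Y_{u,w}$ lies in a tame carrier.
\end{lemma}
\begin{proof}
Suppose first that $Y\subseteq K$. Finitely many distinct affine maps take pairwise distinct values at some point of $\Z^4$, and these values stay distinct modulo $2^l$ for large $l$. So $Y$ is separated by a word in the letters $z_\varepsilon$.

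Now let $Y\subseteq H(I,J)$ with $J-I\subseteq E$. Every element of $H(I,J)$ can be written as $\ell_b\ell_ct^\theta$, where $\ell_b$ is a word in the $b_k$ and $\ell_c$ is a word in the $c_m$. Its image under $\rho_0$ determines $\theta$, as an exponent sum of $\tau$. It also determines $\ell_b$ and $\ell_c$, because the elements $\tau^k\beta\tau^{-k}$ and $\tau^m\gamma\tau^{-m}$ form a free family. Thus $\rho_0$ is injective on $Y$. If $w$ separates $\rho_0(Y)\subseteq K$, then $y_0w$ separates $Y$.

The second assertion follows from Lemma \ref{Lem:Step}, since $f(E)\subseteq E$ and sections of elements of $K$ lie in $K$.
\end{proof}

\begin{proposition}\label{Prop:Yes}
If every integer terminates, then the action is eventually separated.
\end{proposition}
\begin{proof}
Let $Y\subseteq G$ be finite, with projection to $H$ contained in $H(I,J)$. Choose $l\geq1$ such that, for each $n\in J-I$, the iterate $f^l(n)$ is either undefined or in $E$. Let $u,w\in X^l$. If some letter of $w$ is not a working letter, then $Y_{u,w}$ lies in a tame carrier by Lemmas \ref{Lem:Step}(1) and \ref{Lem:Tame}. Otherwise, by Lemma \ref{Lem:Step}(2), it is empty or lies in some $H(I_l,J_l)$ with $J_l-I_l\subseteq f^l(J-I)\subseteq E$. In both cases it is separated, by Lemma \ref{Lem:Tame}.
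\end{proof}

\begin{proposition}\label{Prop:No}
If $n$ does not terminate, then $[b_0,c_n]$ acts trivially on $X^\omega$ and is not null.
\end{proposition}
\begin{proof}
Let $W$ be the set of commutators $[b_k,c_{k+n}]$, where $k\in\Z$ and $n$ does not terminate. Such an $n$ is not in $E$, so $1\notin W$. Each element of $W$ fixes every letter, and has trivial sections at the letters $y_j$ and $z_\varepsilon$. Its section at $x_{i,j}$ is $\varphi_i([b_{k-j},c_{k-j+n}])$, which is trivial unless $j\equiv k$ and $i\equiv n\pmod p$. For that letter $i\in D$, because $n$ is in the domain of $f$, and the section is
$$[b_{k'},c_{k'+f(n)}]\in W,\qquad k'=a_i(k-j)/p .$$
By induction on length, each element of $W$ fixes every word and has a nontrivial section at every level.
\end{proof}

Putting these facts together, we obtain the main result of this section.

\begin{theorem}\label{Thm:Collatz}
For every Collatz system $f$ and every field $\F$, the group $V_f$ and the algebra $\A_f$ are finitely presented, and the following are equivalent:
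\begin{enumerate}
\item Every integer terminates.
\item The action of $\mathcal S(G)$ on $X^\omega$ is topologically free.
\item The group $V_f$ is simple.
\item The algebra $\A_f$ is simple.
\end{enumerate}
If these conditions fail, then $V_f$ has an infinite proper quotient.
\end{theorem}
\begin{proof}
The group $G$ is finitely presented, hence so are $V_f$ (Corollary \ref{Cor:FP}) and $\A_f$. If (1) holds, then (2), (3) and (4) follow from Propositions \ref{Prop:Yes} and \ref{Prop:Criterion} and Lemma \ref{Lem:Perfect}. If (1) fails, apply Proposition \ref{Prop:No} and Lemma \ref{Lem:TopFree}.
\end{proof}

\begin{example}
Take $p=2$, $D=\{0,1\}$, $f(2k)=k$ and $f(2k+1)=3k+2$. Let $E$ be the union of the five cycles through $0$, $1$, $-1$, $-5$ and $-17$. We obtain a finitely presented group, acting on sequences over $24$ letters, which is simple if and only if every integer reaches one of these cycles. The latter statement is the usual extension of the $3x+1$ conjecture to all of $\Z$ (see \cite{Lagarias}).
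\end{example}

\section{Counter machines}

We next produce Collatz systems for which termination is $\Pi^0_2$-complete. The encoding is Conway's \cite{Conway}, and the hardness statement is a variant of the theorem of Kurtz and Simon \cite{KS}. We give a proof, because we need a fixed modulus and one further property of the machines.

\begin{definition}
A \emph{counter machine} has counters $1,\dots,r$, with values in $\N=\{0,1,\dots\}$, and states $0,\dots,N-1$. Each state carries one instruction of the following kinds:
\begin{enumerate}
\item[(i)] halt;
\item[(ii)] add a constant $s\geq0$ to counter $j$, and go to state $q'$;
\item[(iii)] if counter $j$ is positive, subtract $1$ from it and go to $q'$; otherwise go to $q''$.
\end{enumerate}
The machine is \emph{mortal} if it halts from every configuration, that is, from every state and all counter values. It is \emph{sweeping} if, in every infinite run, each counter is zero at some time.
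\end{definition}

Let $R(e,x,y)$ be the primitive recursive predicate ``program $e$ halts on input $x$ within $y$ steps''. The set $\Tot=\{e\mid\forall x\,\exists y\ R(e,x,y)\}$ is $\Pi^0_2$-complete \cite{Soare}.

\begin{lemma}\label{Lem:Machines}
There are sweeping counter machines $M_e$ $(e\in\N)$ such that $M_e$ is mortal if and only if $e\in\Tot$. They differ only in the constant $s=e$ of a single instruction.
\end{lemma}
\begin{proof}
Call a routine \emph{safe} if it reaches its exit from each of its states, whatever the counter values. Additions are safe, and so are concatenations of safe routines. If $\Pi$ is safe and does not change the counter $Z$, then
$$\textsf{while } Z>0 \textsf{ do } (\text{subtract $1$ from $Z$};\ \Pi)$$
is safe. So clearing a counter is safe, and so is transferring its contents to other counters. Using a spare counter, copying is safe as well.

Every primitive recursive function is computed by a \emph{loop program} \cite{MR}. Such a program is built from clearing, incrementing and copying, by concatenation and by loops whose number of repetitions is the value of a counter on entry. We implement each loop by copying this value to a counter reserved for it and using the construction above. This gives a safe routine $\Pi$ which, when started at its entry, clears its work counters, preserves three counters $Z_e,Z_x,Z_y$, and makes a flag counter positive exactly when $R(Z_e,Z_x,Z_y)$ holds.

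The machine $M_e$ repeats the following cycle.
\begin{enumerate}
\item Clear $Z_e$, add $e$ to $Z_e$, and add $1$ to $Z_y$.
\item Run $\Pi$, and halt if the flag is positive.
\item Clear a spare counter. Transfer each of the other counters to it and back, one after another.
\end{enumerate}
By safety, every run halts or reaches the start of the cycle, and every cycle is completed unless the machine halts. Step (3) therefore makes $M_e$ sweeping. From the start of the cycle, with $Z_x=x$ and $Z_y=y$, the machine halts if and only if $R(e,x,y')$ holds for some $y'>y$. Since $R$ is monotone in its last variable, $M_e$ is mortal if and only if $e\in\Tot$.
\end{proof}

\begin{noname}\label{Encoding}
Let $M$ be a counter machine. Let $p_1=2,p_2,\dots,p_r$ be the first $r$ primes, and put $P=p_1\cdots p_r$ and $p=NP$. Write each integer as $Nm+q$ with $0\leq q<N$. If $m\neq0$, this integer encodes the configuration with state $q$ in which counter $j$ holds the exponent of $p_j$ in $m$. We leave $f$ undefined when $q$ is a halting state. Otherwise we set
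$$f(Nm+q)=\begin{cases}Np_j^sm+q'&\text{for an instruction (ii)},\\
Nm/p_j+q'&\text{for an instruction (iii), if }p_j\mid m,\\
Nm+q''&\text{for an instruction (iii), if }p_j\nmid m.\end{cases}$$
In each case $m$ is multiplied by a nonzero rational number $\lambda$. Both $\lambda$ and the new state depend only on the class $i$ of $Nm+q$ modulo $p$. So $f$ has the form required in Definition \ref{Def:Collatz}, with $a_i=\lambda p$.

The integers $0,\dots,N-1$, for which $m=0$, are mapped among themselves. Let $E$ consist of those whose orbit never leaves the domain of $f$. This defines a Collatz system $f_M$.
\end{noname}

\begin{lemma}\label{Lem:Mortal}
Every integer terminates for $f_M$ if and only if $M$ is mortal.
\end{lemma}
\begin{proof}
The integers with $m=0$ terminate, by the choice of $E$. If $m\neq0$, the orbit avoids $E$ and follows the run of $M$ from the encoded configuration. Every configuration is encoded by some integer.
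\end{proof}

\section{The word problem}

Throughout this section, $f=f_M$ for a sweeping machine $M$, and $\F$ is a computable field. We will decide whether an element of $\F G$ is null without deciding whether any run of $M$ halts. The reason this is possible is that $f$ preserves the ratio of two values of $m$ for as long as they follow the same instructions.

\begin{definition}
Let $U$ be the multiplicative group of rational numbers $u/v$, where $u$ and $v$ are integers prime to $P$ and $u\equiv v\pmod P$. A carrier $H(I,J)$ is \emph{coherent} if $I$ and $J$ are nonempty and
$$J-I=\{Nm_1+q,\dots,Nm_k+q\}$$
for a single state $q$ and nonzero integers $m_1,\dots,m_k$ whose pairwise ratios lie in $U$. A carrier is \emph{settled} if it is tame or coherent.
\end{definition}

It is clearly decidable whether a carrier is settled.

\begin{lemma}\label{Lem:Settled}
A nonzero element $\alpha\in\F G$ supported in a settled carrier is not null.
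\end{lemma}
\begin{proof}
For tame carriers, use Lemma \ref{Lem:Tame} and Remark \ref{Rem:Sep}. So let $\alpha$ be supported in a coherent carrier $H(I,J)$. It suffices to find a nonzero entry of $\alpha$ at level one that is supported in $K$ or in a coherent carrier. Indeed, repeating the argument then either reaches the tame case or gives nonzero entries at all levels.

The integers $m_1,\dots,m_k$ are congruent modulo $P$, so $J-I\subseteq i+p\Z$ for some $0\leq i<p$. Hence $I\subseteq j'+p\Z$ and $J\subseteq j'+i+p\Z$ for some $0\leq j'<p$. Choose $j$ such that some element of the support of $\alpha$ maps $x=x_{i,j}$ to $x'=x_{i,j'}$.

The homomorphism $\ell\mapsto\varphi_i(t^{-j'}\ell t^{j'})$ sends the lamps indexed by $I$ and $J$ to distinct members of a free family. For $i\notin D$ this is immediate from (\ref{Phi}). For $i\in D$, their images are the lamps indexed by $I'$ and $J'$, and $J'-I'=f(J-I)$ is disjoint from $E$. So this homomorphism is injective on the group that these lamps generate. In \eqref{eq:Section}, the exponent of $t$ (or of $\tau$) determines $\theta$, because $a_i\neq0$. Thus $h\mapsto h|_x$ is injective on $\{h\in H(I,J)\mid h(x)=x'\}$, and so $\alpha_{x',x}\neq0$.

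If $i\notin D$, this entry is supported in $K$. If $i\in D$, it is supported in $H(I',J')$, which is coherent because $f$ multiplies $m_1,\dots,m_k$ by the same number and gives them the same new state.
\end{proof}

\begin{proposition}\label{Prop:Decide}
There is an algorithm which, given a sweeping machine $M$ and an element $\alpha\in\F G$, decides whether $\alpha$ is null.
\end{proposition}
\begin{proof}
We build a finitely branching tree with root $\alpha$. The children of a node are its entries at level one, each labelled with the carrier provided by Lemma \ref{Lem:Step}; we omit entries for which $x$ and $x'$ lie in different blocks, as they vanish. A node with a settled carrier is not expanded further. If the tree is finite, then by Lemma \ref{Lem:Settled} the element $\alpha$ is null exactly when all leaves are zero in $\F G$. This can be checked, since $G$ has solvable word problem.

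Suppose that the tree has an infinite branch. It uses only working letters, and its carriers $H(I_l,J_l)$ are never settled. The sets $I_l$ and $J_l$ are nonempty and their sizes do not increase, so after discarding an initial segment we may assume that the sizes are constant. By the formulas in Lemma \ref{Lem:Step}(2), each $\Delta_l=J_l-I_l$ then lies in a single class $i_l+p\Z$ with $i_l\in D$, and $\Delta_{l+1}=f(\Delta_l)$. In particular, the elements of $\Delta_0$ have a common state $q$, and their orbits never leave the domain of $f$.

If $\Delta_0=\{q\}$, then $q\in E$ and the carrier is tame, a contradiction. Otherwise fix $Nm+q\in\Delta_0$ with $m\neq0$, and let $Nm'+q$ be any element of $\Delta_0$. Denote by $m_l$ and $m_l'$ the values of $m$ and $m'$ after $l$ steps. Then
$$m_l'\equiv m_l\pmod P\qquad\text{and}\qquad m'_l/m_l=m'/m\qquad\text{for all }l .$$
Since $M$ is sweeping, for each $j$ there is $l$ with $p_j\nmid m_l$. Therefore $m'/m$ is a $p_j$-adic unit congruent to $1$ modulo $p_j$. As this holds for all $j$, we get $m'/m\in U$. So $H(I_0,J_0)$ is coherent, again a contradiction. By K\"onig's lemma, the tree is finite.
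\end{proof}

\begin{corollary}\label{Cor:WP}
The word problems of $V_f$ and $\A_f$ are solvable, uniformly in $M$.
\end{corollary}
\begin{proof}
From a word in the generators of $V_f$ we compute a table, and apply Lemma \ref{Lem:Null}(2) and Proposition \ref{Prop:Decide} over the field of two elements. An element of $\A_f$ is zero exactly when its homogeneous components are, and these are tested by Lemma \ref{Lem:Null}(1), (3) and Proposition \ref{Prop:Decide}.
\end{proof}

\section{The complexity of simplicity}

We can now assemble the preceding sections into our main result.

\begin{theorem}\label{Thm:Main}
There is a computable sequence of finite presentations of groups $V_e$ $(e\in\N)$, with bounded numbers of generators and relators, such that:
\begin{enumerate}
\item One algorithm solves the word problem in all the $V_e$.
\item If $e\in\Tot$, then $V_e$ is an infinite simple group.
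\item If $e\notin\Tot$, then $V_e$ has an infinite proper quotient.
\end{enumerate}
Likewise, for every computable field $\F$ there is a computable sequence of finite presentations of $\F$-algebras $\A_e$, with uniformly solvable word problem, such that $\A_e$ is simple if and only if $e\in\Tot$.
\end{theorem}
\begin{proof}
Let $f_e$ be the Collatz system of the machine $M_e$ of Lemma \ref{Lem:Machines}, and put $V_e=V_{f_e}$ and $\A_e=\A_{f_e}$. By (\ref{Encoding}), the data $p$, $D$ and $E$ do not depend on $e$. So neither do $X$ and $G$, while the sections of the generators of $G$ are computable from $e$. Corollary \ref{Cor:FP} and Definition \ref{Def:A} give the presentations, and Corollary \ref{Cor:WP} solves the word problems. The remaining assertions follow from Theorem \ref{Thm:Collatz} and Lemmas \ref{Lem:Machines} and \ref{Lem:Mortal}.
\end{proof}

\begin{corollary}\label{Cor:Complete}
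Each of the following sets is $\Pi^0_2$-complete under many-one reductions:
\begin{enumerate}
\item The finite presentations of simple groups.
\item The finite presentations of just infinite groups.
\item The finite presentations of simple algebras over a given computable field.
\item The finite presentations of simple rings.
\end{enumerate}
Each problem remains $\Pi^0_2$-hard if the input includes an algorithm solving the word problem.
\end{corollary}
\begin{proof}
For finite presentations, triviality of a word, triviality of the object presented, and finiteness of a group are all $\Sigma^0_1$ conditions. An object is simple if it is nontrivial and every word either is trivial or, when added as a relation, makes the object trivial. This is a $\Pi^0_2$ condition. For (2), require instead that the group be infinite and that adding any nontrivial word make it finite. Hardness is Theorem \ref{Thm:Main}; for (4), take $\F$ to be the field of two elements.
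\end{proof}

\begin{corollary}
No $\Sigma^0_2$ set of finite presentations of simple groups represents every finitely presented simple group up to isomorphism. In other words, these groups cannot be listed even with an oracle for the halting problem.
\end{corollary}
\begin{proof}
Isomorphism of finitely presented groups is a $\Sigma^0_1$ relation. Such a set would therefore make simplicity a $\Sigma^0_2$ property, contrary to Corollary \ref{Cor:Complete}.
\end{proof}

\begin{remark}
Every group $V_f$ contains $T$, and hence contains all finite groups. So our construction does not determine the complexity of simplicity among torsion-free finitely presented groups.
\end{remark}

\end{document}
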